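\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\loc}{{\rm loc}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title[Optimal partial regularity for nonlinear diffusion]{Optimal partial regularity for nonlinear diffusion equations with degenerate and discontinuous coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

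\begin{document}

\begin{abstract}
We study the continuity of the density $\beta(u)$ in the filtration equation $\partial_t\beta(u)=\Delta u$ with a bounded drift. The continuous nondecreasing function $\beta$ may be flat at some values and have infinite slope at others, as in the gradient flows with discontinuous diffusion coefficients of Kwon and M\'esz\'aros. Under a mild condition, which holds for every absolutely continuous $\beta$, we prove that the density of a bounded solution is continuous outside a set of parabolic Hausdorff dimension at most $d-3$. This set is empty if $d\le2$, and the bound is attained. For a given $\beta$, discontinuities occur if and only if the equation has a nontrivial bounded backward self-similar solution. For porous medium diffusion with a jump, they occur exactly when the jump reaches a critical size, which we compute for exponents below a threshold of Joseph--Lundgren type.
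\end{abstract}

\maketitle

2020 Mathematics Subject Classification: 35K65; 35B65; 35C06; 35R35.

\tableofcontents

\section{Introduction}

The subject of this paper is the continuity of the density $\rho$ in equations of the form
\begin{equation}\label{eq:intro}
\partial_t\rho=\Delta u+\nabla\cdot(\rho\nabla\Phi),\qquad \rho=\beta(u),
\end{equation}
where $x\in\R^d$, the potential $\Phi$ is Lipschitz, and $\beta$ is continuous and nondecreasing. Equivalently, $u\in\varphi(\rho)$ with $\varphi=\beta^{-1}$. Where $\beta$ has infinite slope the diffusion degenerates. Where $\beta$ is flat, $\varphi$ jumps and the equation is elliptic. We allow both behaviors, at any number of values.

Our starting point is the work of Kwon and M\'esz\'aros \cite{KM}. Motivated by sandpile models and starvation driven diffusion, they solve \eqref{eq:intro} with the no-flux condition, as the Wasserstein gradient flow of $\int S(\rho)+\Phi\rho$ for a strictly convex $S$ with a corner at $\rho=1$. In this case
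\begin{equation}\label{eq:S}
\varphi(\rho)=\rho S'(\rho)-S(\rho)+S(0)\quad\text{has a jump of size}\quad J:=S'(1+)-S'(1-)\quad\text{at }\rho=1,
\end{equation}
and $u$ is their quantity $L_S(\rho,p)$ up to a constant. They describe the critical region $\{\rho=1\}$ by a three phase free boundary problem. That description is formal, and its first hypothesis is that the density is continuous \cite[Section 7.2]{KM}. The same combination of a degenerate dry state and an elliptic saturated state appears in the Richards equation for partially saturated media.

\medskip

The continuity problem for \eqref{eq:intro} is classical. Equations with one degenerate or singular value were treated in \cite{CE,DiB,Sac,Zie}. DiBenedetto and Vespri \cite{DV} proved that $u$ is continuous for every maximal monotone graph $\beta$ whose slope is bounded below; see \cite{GL} for later developments. DiBenedetto and Gariepy \cite{DG} proved that $\beta(u)$ is continuous in the elliptic-parabolic problem with Lipschitz $\beta$; see also \cite{KS}. The porous medium type models of \cite{KM} satisfy neither slope condition. Very recently, Cassanello, Henriques, Kurki Sch\"atzler and Liao \cite{CHKL} constructed bounded discontinuous self-similar solutions of doubly nonlinear equations of $p$-Laplace type with $p\ne2$. In their examples one extreme value persists while the other is reached in finite time. We shall see that this is the only way in which continuity can fail for \eqref{eq:intro}.

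It does fail. Let $d\ge3$, $m>1$, and $S(\rho)=\rho^m/(m-1)$ on $[0,1]$, so that $\beta(u)=\min\{u^{1/m},1\}$ on $[0,1+J]$. Put $R^2=2m(d+\frac2{m-1})$, $J^\sharp=\frac{2m}{(m-1)(d-2)}$ and
\begin{equation}\label{eq:example}
U^\sharp(y)=\begin{cases}(|y|/R)^{2m/(m-1)},&|y|\le R,\\ 1+J^\sharp\big(1-(R/|y|)^{d-2}\big),&|y|\ge R.\end{cases}
\end{equation}
If $J\ge J^\sharp$, the function equal to $U^\sharp(x/\sqrt{-t})$ for $t<0$ and to $1+J^\sharp$ for $t\ge0$ is a bounded solution of \eqref{eq:intro} with $\Phi=0$ (see Section \ref{sec:jump}). Its density vanishes at $x=0$ for all $t<0$, and equals $1$ for $t\ge0$. We therefore ask how large the set of discontinuities can be, and for which $\beta$ it can be nonempty.

\medskip

In order to include boundary points, we work with
\begin{equation}\label{eq:main}
\sigma\,\partial_t\beta(u)=\nabla\cdot(A\nabla u+F)
\end{equation}
in an open subset of $\R^{d+1}$. Here $\sigma(x)>0$ is continuous, $A(x,t)$ is continuous, symmetric and positive definite, and $F\in L^\infty_\loc$. A \emph{solution} is a locally bounded distributional solution with $\nabla u\in L^2_\loc$, and its density is $\rho=\beta(u)$.

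\begin{assumption}\label{as:beta}
The function $\beta:\R\to\R$ is continuous and nondecreasing. Every interval on which it is not constant contains a point where $\beta'$ exists and $0<\beta'<\infty$.
\end{assumption}

This holds for every locally absolutely continuous nondecreasing $\beta$ and for all the models of \cite{KM}. It is assumed throughout. We denote by $u_*(X)$ and $u^*(X)$ the essential lower and upper limits of $u$ at $X=(x,t)$, and set $\rho_*=\beta(u_*)$, $\rho^*=\beta(u^*)$. The \emph{singular set} is
\[
\Sigma:=\{\rho_*<\rho^*\}.
\]
The function $\rho^*$ is continuous at every point outside $\Sigma$, and coincides with $\rho$ almost everywhere there. Parabolic Hausdorff measures and dimension refer to the distance $\max\{|x-x'|,|t-t'|^{1/2}\}$, for which $\R^{d+1}$ has dimension $d+2$. Our main result is the following.

\begin{theorem}\label{thm:dim}
Let $u$ be a solution of \eqref{eq:main}. If $d\le2$, then $\Sigma$ is empty. If $d\ge3$, then $\Sigma$ has parabolic Hausdorff dimension at most $d-3$.
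\end{theorem}

The bound is attained for every $d\ge3$, as one sees by adding $d-3$ dummy variables to the three-dimensional solution \eqref{eq:example}. It implies that the singular times form a set of dimension at most $(d-3)/2$. In three space dimensions both sets have dimension zero.

To decide whether $\Sigma$ can be nonempty, call a bounded continuous $U\in H^1_\loc(\R^d)$ a \emph{profile} if $\beta(U)$ is not constant and, for some constant $U_\infty$,
\begin{equation}\label{eq:profile}
\Delta U=\tfrac12\,y\cdot\nabla\beta(U)\ \text{ in }\R^d,\qquad \lim_{R\to\infty}\fint_{B_R}|U-U_\infty|=0.
\end{equation}

\begin{theorem}\label{thm:crit}
For a compact interval $I$, the following are equivalent.
\begin{itemize}
\item[(1)] Some equation \eqref{eq:main} has a solution with values in $I$ and $\Sigma\ne\emptyset$.
\item[(2)] There is a profile with values in $I$.
\end{itemize}
If $\beta$ is concave on $I$, the profile can be taken radial.
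\end{theorem}

For the problem of \cite{KM} this criterion becomes a condition on the size of the jump. Let $S$ be continuous, convex and superlinear on $[0,\infty)$ and $C^2$ on $(0,\infty)\setminus\{1\}$. Suppose that $S''$ has a positive lower bound on $[1/M,M]\setminus\{1\}$ for each $M>1$. Let $\beta$ be the inverse of the graph \eqref{eq:S}, extended by $\beta(k)=k$ for $k<0$. We consider bounded solutions $0\le u\in L^2(0,T;H^1(\Omega))$ of \eqref{eq:intro} in a smooth bounded domain $\Omega$, with the no-flux condition. The bounded solutions constructed in \cite{KM} belong to this class, because their velocity is in $L^2(\rho)$.

\begin{theorem}\label{thm:jump}
In this setting the following hold in $\overline\Omega\times(0,T)$.
\begin{itemize}
\item[(1)] The set $\Sigma$ is relatively closed and satisfies the conclusions of Theorem \ref{thm:dim}. At each of its points, $\rho_*=0$ and $\rho^*=1$. It is empty if $\rho S''(\rho)$ has a positive lower bound near $\rho=0$.
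\item[(2)] Let $d\ge3$ and $S(\rho)=\rho^m/(m-1)$ on $[0,1]$, with $m>1$. There is $J^*=J^*(m,d)>0$ with the following property. If $J<J^*$, then $\Sigma$ is always empty. If $J\ge J^*$, there are a ball $\Omega$ and a continuous probability density $\rho_0$ such that the solution with $\Phi=0$ and initial datum $\rho_0$ has $\Sigma\ne\emptyset$.
\item[(3)] We have $J^*\le\dfrac{2m}{(m-1)(d-2)}$, with equality if and only if $m\le1+\dfrac1{1+\sqrt{2d}}$.
\end{itemize}
\end{theorem}

Thus, in the range of equality, all bounded solutions have continuous density if and only if $S'(1+)<\frac d{d-2}S'(1-)$. The model energy of \cite[Section 5.1]{KM} has $S'(1+)=2S'(1-)$, so it produces discontinuities for every $m>1$ when $d\ge4$.

\medskip

Let us comment on the proofs. We know of no monotonicity formula for \eqref{eq:main}, and blow-up limits have no evident symmetry. We run Federer's dimension reduction \cite{Fed70} on a limit whose range is as small as possible. At most of its singular points, this limit approaches both its infimum and its supremum. According to the slope of $\beta$, each of the two values either persists backward in time or fills a whole time slice, and the two must behave differently. It follows that $\int_{-\infty}^0u\dd t$ is a quadratic form whose kernel contains these points. The form has rank at least three because bounded subharmonic functions in the plane are constant. Finally, the infimum of all rescalings of $\int_{-\infty}^tu$ is a self-similar supersolution, and from it we construct a profile.

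Several ingredients come from elsewhere. Time integration and quadratic blow-ups are standard for the obstacle problem and for contracting Hele-Shaw bubbles \cite{Caf,EE}. The reflection argument follows Aronson and Caffarelli \cite{AC}, and the truncation in Lemma \ref{lem:exist} is the usual method of lower and upper solutions \cite{DH}. Theorem \ref{thm:crit} is analogous to the role of quasi-harmonic spheres in the harmonic map flow \cite{LW}, and the exponent in Theorem \ref{thm:jump}(3) arises in the same way as that of Joseph and Lundgren \cite{JL}.

Section \ref{sec:blow} contains the compactness results, and Section \ref{sec:entire} the analysis of entire solutions. The three theorems are proved in Sections \ref{sec:dim}, \ref{sec:self} and \ref{sec:jump}. Section \ref{sec:disc} gives a further example and some open questions. Standard tools are stated in the appendix.

\section{A De Giorgi lemma and blow-up limits}\label{sec:blow}

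We write $Q_r(X)=B_r(x)\times(t-r^2,t+r^2)$ and $Q_r=Q_r(0)$. For $\eta>0$ the set $\Sigma_\eta:=\{\rho^*-\rho_*\ge\eta\}$ is relatively closed. Time slices $\rho(t)=\rho(\cdot,t)$ refer to the weakly continuous representative.

Suppose that $|u|,|F|\le\Lambda$ in $Q_1$, and that $\sigma$ and the eigenvalues of $A$ lie in $[\Lambda^{-1},\Lambda]$. For $|k|\le\Lambda$ put $G_k(u)=\int_{-\infty}^u(s-k)_+\dd\beta(s)$. Lemma \ref{lem:chain} and Young's inequality give, for every cutoff $0\le\zeta\le1$ supported in $Q_1$,
\begin{equation}\label{eq:energy}
\esssup_t\int\zeta^2G_k(u)+\iint|\nabla(\zeta(u-k)_+)|^2\le C\big(1+\|\nabla\zeta\|_\infty^2+\|\partial_t\zeta\|_\infty\big)\,|\{u>k\}\cap\operatorname{spt}\zeta|.
\end{equation}

\begin{lemma}\label{lem:DG}
In this situation, let $-\Lambda\le k_0<k_1\le\Lambda$ and $\beta(k_0)<\beta(k_1)$. There is $\nu=\nu(d,\Lambda,\beta,k_0,k_1)>0$ such that $|\{u>k_0\}\cap Q_1|\le\nu$ implies $u\le k_1$ a.e.\ in $Q_{1/2}$. The symmetric statement for lower bounds also holds.
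\end{lemma}

\begin{proof}
Choose $k_*\in(k_0,k_1)$ with $0<\beta'(k_*)<\infty$. If $h>0$ is small, the levels $\ell_j=k_*-2^{-j}h$ exceed $k_0$ and satisfy $\beta(\ell_{j+1})-\beta(\ell_j)\ge c2^{-j}$. Hence $G_{\ell_j}(u)\ge c4^{-j}$ where $u>\ell_{j+2}$. Set
\[
r_j=\tfrac12+2^{-j-1},\qquad Y_j=|\{u>\ell_j\}\cap Q_{r_j}|,\qquad E_t=\{u(\cdot,t)>\ell_{j+2}\}\cap B_{r_{j+2}}.
\]
We apply \eqref{eq:energy} with $k=\ell_j$ and a cutoff between $Q_{r_{j+1}}$ and $Q_{r_j}$, and the Sobolev inequality with some exponent $q>2$. On $|t|<r_{j+2}^2$ this gives
\[
\esssup_t|E_t|+\int|E_t|^{2/q}\dd t\le C16^jY_j.
\]
Therefore $Y_{j+2}\le C^{j+1}Y_j^{2-2/q}$, and $Y_{2j}\to0$ if $Y_0$ is small.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $u_n$ be solutions of \eqref{eq:main} with values in a compact interval $I$, on domains exhausting $\R^{d+1}$. Suppose that $\sigma_n$ and $A_n$ converge locally uniformly to positive constants $\sigma_0$ and $A_0$, and that $F_n\to0$ in $L^\infty_\loc$. Along a subsequence, $u_n$ and $\nabla u_n$ converge weakly in $L^2_\loc$ to $u$ and $\nabla u$, where $u$ solves $\sigma_0\partial_t\beta(u)=\nabla\cdot(A_0\nabla u)$. Moreover, $\rho_n\to\rho=\beta(u)$ in $L^1_\loc$, and $\rho_n(t)\rightharpoonup\rho(t)$ for every $t$. If $X_n\to X$, then
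\begin{equation}\label{eq:usc}
\rho_*(X)\le\liminf_n(\rho_n)_*(X_n),\qquad \limsup_n\rho_n^*(X_n)\le\rho^*(X).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:energy}, $\nabla u_n$ is bounded in $L^2_\loc$. Since $\beta$ is uniformly continuous on $I$, the spatial translates of $\sigma_n\rho_n$ are equicontinuous in $L^1_\loc$. By the equation, the spatial mollifications of $\sigma_n\rho_n$ are equicontinuous in time. This gives both convergences of $\rho_n$ to some $\rho$. Passing to the limit in $(\rho_n-\beta(k))(u_n-k)\ge0$ for rational $k$, we obtain $\rho=\beta(u)$.

If the second inequality in \eqref{eq:usc} fails, choose $k_0,k_1\in I$ with
\[
\rho^*(X)<\beta(k_0)<\beta(k_1)<\limsup_n\rho_n^*(X_n).
\]
For a small fixed $r$ we have $|\{u_n>k_0\}\cap Q_r(X)|\to0$. Lemma \ref{lem:DG} then gives $u_n\le k_1$ in $Q_{r/2}(X)$ for large $n$, a contradiction. The first inequality is symmetric.
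\end{proof}

The lemma applies to $u_n(x,t)=u(x_0+r_nx,t_0+r_n^2t)$ with $r_n\to0$, after truncating the domain so that the values lie in a fixed interval. We call the limits \emph{blow-ups} at $X_0=(x_0,t_0)$. They take values in $[u_*(X_0),u^*(X_0)]$. After a linear change of the space variable, each of them is an \emph{entire solution}, that is, a bounded solution of
\begin{equation}\label{eq:model}
\partial_t\beta(u)=\Delta u
\end{equation}
in $\R^{d+1}$.

\section{Entire solutions and their extremal points}\label{sec:entire}

Let $u$ be an entire solution with nonconstant density. We call $X$ \emph{extremal} if $u_*(X)=\essinf u$ and $u^*(X)=\esssup u$. The form of \eqref{eq:model} is preserved when constants are added to $u$ and to $\beta$. It is also preserved by the \emph{flip}, which replaces $u$ by $-u$ and $\beta(k)$ by $-\beta(-k)$. The main result of this section reads as follows.

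\begin{proposition}\label{prop:struct}
Suppose that the origin is extremal. After a flip if necessary, and after subtracting constants so that $\essinf u=0$ and $\beta(0)=0$, the following hold with $K=\esssup u$ and $b=\beta(K)$.
\begin{itemize}
\item[(1)] $\displaystyle\limsup_{k\downarrow0}\frac{\beta(k)}k=\infty$ and $\displaystyle\liminf_{k\uparrow K}\frac{b-\beta(k)}{K-k}=0$.
\item[(2)] The function $W(x,t)=\int_{-\infty}^tu(x,s)\dd s$ is finite and satisfies $\Delta W=\rho$. Moreover, $P:=W(\cdot,0)$ is a nonnegative quadratic form with $\Delta P=b$.
\item[(3)] The rank of $P$ is at least $3$, and every extremal point belongs to $\{P=0\}\times\{0\}$.
\end{itemize}
\end{proposition}

We shall use the time integrals
\begin{equation}\label{eq:V}
V_{t_1,t_2}=\int_{t_1}^{t_2}u(\cdot,t)\dd t,\qquad \Delta V_{t_1,t_2}=\rho(t_2)-\rho(t_1).
\end{equation}
They are bounded and have bounded Laplacian. Hence they are globally Lipschitz, and their point values make sense. In the next three lemmas $\beta(0)=0$.

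\begin{lemma}\label{lem:refl}
Let $v\ge0$ be the solution in $B_R$ with zero boundary values and initial density $f$, given by Lemma \ref{lem:comparison}. For almost every time:
\begin{itemize}
\item[(1)] if $f$ is constant, then $v$ is radially nonincreasing;
\item[(2)] if $R=5\e$ and $f=0$ outside $B_\e$, then $\essinf_{B_{2\e}}v\ge\esssup_{B_{5\e}\setminus B_{4\e}}v$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H$ be a hyperplane not containing the origin, and let $\cO$ be the smaller cap which it cuts from $B_R$. Denote reflection in $H$ by $y\mapsto y^H$. If $f(y)\le f(y^H)$ in $\cO$, then Lemma \ref{lem:comparison} in $\cO$ gives $v(y,t)\le v(y^H,t)$ a.e. We apply this to the bisector of two points $x$ and $y$, with $|x|<|y|$ in case (1), and with $|x|<2\e$, $|y|>4\e$ in case (2). In the latter case $f=0$ in $\cO$. Fubini's theorem concludes the proof.
\end{proof}

\begin{lemma}\label{lem:slow}
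Let $u\ge0$ be an entire solution with $u_*(0)=0$. If $\limsup_{k\downarrow0}\beta(k)/k=\infty$, then $V_{-\tau,0}(0)=0$ for every $\tau>0$.
\end{lemma}

\begin{proof}
Note that $\beta(k)>0$ for $k>0$. By a \emph{good time} we mean a Lebesgue point of $t\mapsto\rho(t)\in L^1_\loc$.

\textbf{Step 1.} We claim that $\essinf_{B_r}\rho(t_0)=0$ for every good $t_0<0$ and every $r>0$. Otherwise $\rho(t_0)\ge\beta(k)$ in $B_r$ for all small $k$. Let $v$ be the solution in $B_r$ with zero boundary values and density $\beta(k)$ at time $t_0$. Then $0\le v\le\min\{k,u\}$. Fix $0\le\zeta\in C_c^\infty(B_r\setminus\overline B_{r/2})$ with $\int\zeta=1$. By Lemma \ref{lem:refl}(1) and the equation, for a.e.\ $(x,t)\in B_{r/2}\times(t_0,1)$,
\[
\rho(x,t)\ge\beta(v(x,t))\ge\int\zeta\,\beta(v(\cdot,t))\ge\beta(k)-(1-t_0)\|\Delta\zeta\|_{L^1}\,k.
\]
The right-hand side is positive for a suitable small $k$. This contradicts $u_*(0)=0$.

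\textbf{Step 2.} Suppose that the conclusion fails. Then $V_{t_1,t_2}(0)>0$ for some $t_1<t_2<0$. By the continuity of $V_{t_1,t_2}$, for every small $\e$ there is a good time $t_\e\in(t_1,t_2)$ with $\fint_{B_\e}u(t_\e)\ge c$. Here and below $c,C>0$ do not depend on $\e$. Since $u$ is bounded, it follows that $\int_{B_\e}\rho(t_\e)\ge c\e^d$. Let $v\le u$ be the solution in $B_{5\e}$ with zero boundary values and density $\rho(t_\e)\mathbf 1_{B_\e}$ at time $t_\e$.

Assume that $v=0$ a.e.\ in $(B_{5\e}\setminus B_{4\e})\times(t_\e,t_\e+N\e^2)$. Then $\int\beta(v)$ is constant on this time interval. By the continuity of $\beta$ at $0$, this forces $\int v\ge c\e^d$. Therefore
\[
\frac{\rm d}{{\rm d}t}\int|x|^2\beta(v)=2d\int v\ge c\e^d,\qquad\text{while}\qquad 0\le\int|x|^2\beta(v)\le C\e^{d+2}.
\]
This is impossible for a large $N$ independent of $\e$. Fix such an $N$, and take $\e$ so small that $t_2+N\e^2<0$. By Lemma \ref{lem:refl}(2), $\essinf_{B_{2\e}}u(t)>0$ on a set of negative times of positive measure. This contradicts Step 1.
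\end{proof}

\begin{lemma}\label{lem:fast}
Let $u\ge0$ be an entire solution with $u_*(0)=0$. If $\limsup_{k\downarrow0}\beta(k)/k<\infty$, then $\rho(\cdot,0)=0$ a.e.
\end{lemma}

\begin{proof}
We have $\beta(k)\le C_0k$ on $[0,\esssup u]$. Suppose that $\rho(\cdot,0)$ does not vanish a.e.

\textbf{Step 1.} For every $R$,
\[
\int_{B_R}\Big(r^{-d}\iint_{Q_r(x,0)}|\nabla u|^2\Big)\dd x\le C\int_{-r^2}^{r^2}\int_{B_{R+1}}|\nabla u|^2\longrightarrow0\qquad\text{as }r\to0.
\]
Hence there are a Lebesgue point $x_0\ne0$ of $\rho(\cdot,0)$, with value $c>0$, and radii $r_n\to0$ along which the expression in parentheses tends to zero at $x_0$. The corresponding blow-up at $(x_0,0)$ has zero gradient in $Q_1$. Its density there is thus independent of time, and equal to $c$. By \eqref{eq:usc}, $\rho_*(x_0,0)\ge c$. So $u\ge k$ in $Q_{2r}(x_0,0)$ for some $k>0$ and $0<r<|x_0|$.

\textbf{Step 2.} Let $N=(d-1)/r$ and $\lambda>|x_0|/r^2$. Define $f=0$ on $[0,\infty)$, and let $f$ solve
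\[
f'=-\e-Nf-\lambda\beta(f)\quad\text{on }[-2\lambda r^2,0],\qquad f(0)=0.
\]
If $\e>0$ is small, the bound $\beta(f)\le C_0f$ and Gr\"onwall's inequality show that the solution exists and that $0<f\le k$ on $[-2\lambda r^2,0)$. The function $v=f(|x-x_0|-r-\lambda(t+r^2))$ satisfies, in the sense of distributions on $\{|x-x_0|>r,\ |t|<r^2\}$,
\[
\Delta v-\partial_t\beta(v)\ge\big(f'+Nf+\lambda\beta(f)\big)'\ge0.
\]
It vanishes at $t=-r^2$ and for large $|x|$, and it is at most $k$ on $|x-x_0|=r$. By Lemma \ref{lem:comparison} in a large annulus, $u\ge v$. Since $v$ is continuous and $v(0,0)>0$, this contradicts $u_*(0)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:struct}]
\textbf{Step 1.} Normalize so that the range of $u$ is $[0,K]$ and $\beta(0)=0$. Call an end of the range \emph{slow} if the difference quotients of $\beta$ at that end, taken inside the range, are unbounded, and \emph{fast} otherwise. We apply Lemmas \ref{lem:slow} and \ref{lem:fast} to $u$ and to its flip. If both ends were slow, $V_{-1,0}(0)$ would equal both $0$ and $K$. If both were fast, $\rho(\cdot,0)$ would equal both $0$ and $b$. After a flip, then, the lower end is slow and the upper end is fast. Thus every extremal point $(x_1,t_1)$ satisfies
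\begin{equation}\label{eq:ext}
\rho(\cdot,t_1)\equiv b,\qquad V_{t_1-\tau,t_1}(x_1)=0\quad\text{for all }\tau>0.
\end{equation}

\textbf{Step 2.} The function $V=V_{-\tau,0}$ satisfies $V\ge0$, $V(0)=0$ and $\Delta V=b-\rho(-\tau)\in[0,b]$. Harnack's inequality gives $V\le C(d)b|x|^2$. As $\tau\to\infty$, these functions therefore increase locally uniformly to a function $P$ with $0\le P\le Cb|x|^2$. In particular, $u$ is integrable on $B_R\times(-\infty,0)$ for all $R$. So $\rho(-\tau_n)\to0$ in $L^1_\loc$ along some sequence $\tau_n\to\infty$, and $\Delta P=b$. By Liouville's theorem $P$ is a quadratic form. Together with \eqref{eq:V}, this proves (2).

\textbf{Step 3.} The first assertion in (1) says that the lower end is slow. If the second fails, then $K-u\le C(b-\rho)$. With $\phi=\exp(-\sqrt{1+|x|^2})$ we obtain
\[
\frac{\rm d}{{\rm d}t}\int(b-\rho)\phi=\int(K-u)\Delta\phi\ge-C\int(b-\rho)\phi.
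\]
Since $\rho(\cdot,0)\equiv b$, it follows that $\rho\equiv b$ for $t<0$. This contradicts $\rho(-\tau_n)\to0$.

\textbf{Step 4.} Let $L=\{P=0\}$ and, for $z\in L^\perp$, let $h(z)=\sup_{y\in L}V_{-1,0}(z+y)$. This function is bounded, Lipschitz and subharmonic on $L^\perp$, and $0\le h\le P$. If $\dim L^\perp\le2$, then $h$ is constant, hence zero. Then $u=0$ for $-1<t<0$, which contradicts $\rho(\cdot,0)\equiv b$ and weak continuity. So $P$ has rank at least $3$.

Let $(x_1,t_1)$ be extremal. If $t_1>0$, then by \eqref{eq:ext} the function $V_{0,t_1}$ is nonnegative and harmonic, and vanishes at $x_1$. So $u=0$ for $0<t<t_1$, and we reach the same contradiction. The case $t_1<0$ is symmetric. Hence $t_1=0$, and \eqref{eq:ext} gives $P(x_1)=0$.
\end{proof}

\section{The dimension of the singular set}\label{sec:dim}

We denote by $\cH^\alpha$ and $\cH^\alpha_\infty$ the parabolic Hausdorff measure and content; see the appendix.

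\begin{proposition}\label{prop:fed}
Let $u$ be a solution of \eqref{eq:main} with values in a compact interval $I$, and suppose that $\cH^\alpha(\Sigma_\eta(u))>0$ for some $\alpha\ge0$ and $\eta>0$. Then there is an entire solution $v$ with values in $I$ such that the extremal points in $\Sigma_\eta(v)$ form a set of positive $\cH^\alpha$ measure.
\end{proposition}

\begin{proof}
In the situation of Lemma \ref{lem:comp}, \eqref{eq:usc} shows that every open neighborhood of $\Sigma_\eta(u)\cap\overline Q_1$ contains $\Sigma_\eta(u_n)\cap\overline Q_1$ for large $n$. Consequently, the condition
\begin{equation}\label{eq:content}
\cH^\alpha_\infty\big(\Sigma_\eta\cap\overline Q_1\big)\ge\tfrac12
\end{equation}
passes to the limit. By \eqref{eq:density}, at $\cH^\alpha$-almost every singular point in $\Sigma_\eta$, any solution has a blow-up satisfying \eqref{eq:content}.

Let $\mathcal C$ be the class of entire solutions with values in $I$ which satisfy \eqref{eq:content}. Blowing up $u$, changing the space variable linearly, and blowing up again, we see that $\mathcal C\ne\emptyset$. The quantity $\esssup v-\essinf v$ is lower semicontinuous under weak convergence. By Lemma \ref{lem:comp}, it has a minimizer $v\in\mathcal C$.

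At $\cH^\alpha$-almost every $X\in\Sigma_\eta(v)$, some blow-up of $v$ belongs to $\mathcal C$. That blow-up takes values in $[v_*(X),v^*(X)]$. By minimality, $X$ is extremal.
\end{proof}

\begin{corollary}\label{cor:point}
If $u$ solves \eqref{eq:main} and $X\in\Sigma$, there is an entire solution $v$ with values in $[u_*(X),u^*(X)]$ which has an extremal point and satisfies $\beta(\essinf v)=\rho_*(X)$, $\beta(\esssup v)=\rho^*(X)$.
\end{corollary}

\begin{proof}
Let $\eta=\rho^*(X)-\rho_*(X)$. By \eqref{eq:usc}, any blow-up at $X$ has the origin in its set $\Sigma_\eta$. Apply Proposition \ref{prop:fed} to this blow-up, with $\alpha=0$ and $I=[u_*(X),u^*(X)]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
If $d\le2$, Proposition \ref{prop:struct}(3) shows that there are no extremal points, so $\Sigma=\emptyset$ by Corollary \ref{cor:point}. Let $d\ge3$ and $\alpha>d-3$. By Proposition \ref{prop:struct}(3), the extremal points of an entire solution lie in an affine subspace of a time slice, of dimension at most $d-3$. They form an $\cH^\alpha$-null set. Proposition \ref{prop:fed}, applied on compactly contained subdomains, gives $\cH^\alpha(\Sigma_\eta)=0$ for all $\eta>0$. Hence $\cH^\alpha(\Sigma)=0$.
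\end{proof}

\section{Self-similar solutions}\label{sec:self}

In this section $\gamma:\R\to[0,b]$ is continuous and nondecreasing, with $\gamma=0$ on $(-\infty,0]$ and $\max\gamma=b>0$. Also, $P\ge0$ is a quadratic form with $\Delta P=b$. We set $\cU w=\frac12y\cdot\nabla w-w$ and look for $w\in C^1(\R^d)$ with
\begin{gather}
\Delta w=\gamma(\cU w),\label{eq:w}\\
(P-K)_+\le w\le P.\label{eq:bounds}
\end{gather}
Equation \eqref{eq:w} says that $W(x,t)=|t|\,w(x/\sqrt{|t|})$ solves $\Delta W=\gamma(\partial_tW)$ for $t<0$. A continuous $\overline w$ is a \emph{viscosity supersolution} of \eqref{eq:w} if $\Delta\phi\le\gamma(\cU\phi)$ at each point where a smooth function $\phi$ touches it from below.

\begin{lemma}\label{lem:exist}
Suppose that $\gamma(K)=b$, and that \eqref{eq:w} has a viscosity supersolution $\overline w$ satisfying \eqref{eq:bounds}. Then \eqref{eq:w}--\eqref{eq:bounds} has a solution, which is radial if $P$ and $\overline w$ are.
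\end{lemma}

\begin{proof}
Let $\underline w=(P-K)_+$ and $\Pi w=\max\{\underline w,\min\{w,\overline w\}\}$. Consider
\[
\Delta w-w=\gamma\big(\tfrac12y\cdot\nabla w-\Pi w\big)-\Pi w\ \text{ in }B_R,\qquad w=\underline w\ \text{ on }\partial B_R.
\]
The right-hand side is bounded independently of $w$. Schauder's fixed point theorem in $H^1(B_R)$, or in its radial subspace, gives a solution $w\in C(\overline B_R)\cap C^1(B_R)$. Its Laplacian is continuous in $B_R$.

Suppose that $\delta=\max(w-\overline w)>0$. Mollifications of $w$, lowered by a constant, touch $\overline w$ from below at points converging to a maximum point of $w-\overline w$. At that point we obtain $\Delta w\le\gamma(\frac12y\cdot\nabla w-\overline w)$. The equation says that the left side exceeds the right by $\delta$, a contradiction.

Suppose next that $w-\underline w$ has a negative minimum. At the minimum point, $\underline w$ coincides with one of the functions $\ell=0$ and $\ell=P-K$, and $w-\ell$ has a minimum there too. Both functions solve \eqref{eq:w}. Hence $\nabla w=\nabla\ell$ and $\Delta w\ge\Delta\ell=\gamma(\cU\ell)$ at that point, whereas the equation gives $\Delta w<\gamma(\cU\ell)$.

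Thus $\underline w\le w\le\overline w$, and $w$ solves \eqref{eq:w} in $B_R$. Since $0\le\Delta w\le b$, we can let $R\to\infty$ along a sequence for which the solutions converge in $C^1_\loc$.
\end{proof}

\begin{lemma}\label{lem:prof}
Let $w$ solve \eqref{eq:w}--\eqref{eq:bounds}. Then $U=\cU w$ is a profile for $\gamma$, with
\[
U_\infty=\sup(P-w)\le K,\qquad 0=U(0)\le U\le U_\infty,\qquad \gamma(U_\infty)=b.
\]
If $w$ is radial, then $U$ is radially nondecreasing.
\end{lemma}

\begin{proof}
Since $w\in W^{2,2}_\loc\cap C^1$, the function $U$ is continuous and in $H^1_\loc$. Also $U(0)=-w(0)=0$, and $\Delta U=\frac12y\cdot\nabla\Delta w=\frac12y\cdot\nabla\gamma(U)$.

The function $V=P-w$ is subharmonic, with $0\le V\le K$. Its averages over $B_R(y)$ are at least $V(y)$, and as $R\to\infty$ their limit does not depend on $y$. So they tend to $U_\infty:=\sup V$. The superharmonic functions $h_R(y)=U_\infty-V(Ry)\in[0,K]$ therefore tend to zero in $L^1_\loc$. For a cutoff $\zeta$,
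\[
\int\zeta^2|\nabla h_R|^2=\int\zeta^2h_R(-\Delta h_R)+\frac12\int h_R^2\,\Delta\zeta^2\le\int\Big(\frac12h_R^2-Kh_R\Big)\Delta\zeta^2\longrightarrow0.
\]
Hence $U(Ry)=U_\infty-h_R+\frac12y\cdot\nabla h_R\to U_\infty$ in $L^2_\loc$. Since $b-\gamma(U(Ry))=-R^{-2}\Delta h_R\to0$ in distributions, $\gamma(U_\infty)=b$. Now $U$ is harmonic in the open sets $\{U<0\}$ and $\{U>U_\infty\}$. So $U_-$ and $(U-U_\infty)_+$ are subharmonic, and their averages over large balls tend to zero. Both vanish.

In the radial case $g=r^{d-1}U'$ is continuous for $r>0$, and $g'=\frac12r^d(\gamma(U))'$ in distributions. Thus $g$ is nonincreasing on every interval where it is negative. If $g(r_1)<0$, then $U$ is strictly decreasing on $[r_1,\infty)$. This is incompatible with $U\le U_\infty$ and \eqref{eq:profile}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Given a profile, let $u=U(x/\sqrt{-t})$ for $t<0$ and $u=U_\infty$ for $t\ge0$. This solves \eqref{eq:model} for $t<0$, and Lemma \ref{lem:chain} bounds $\nabla u$ in $L^2_\loc$ up to $t=0$. Since $\rho(t)\to\beta(U_\infty)$ in $L^1_\loc$ as $t\uparrow0$, it is an entire solution. Its density is not constant and is invariant under parabolic scaling, so the origin is singular.

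Conversely, assume (1). By Corollary \ref{cor:point}, there is an entire solution with values in $I$ and an extremal point. We normalize it as in Proposition \ref{prop:struct}, and let $\gamma=\beta$ on $[0,K]$, extended by constants. For $t<0$ the function $W$ satisfies
\begin{equation}\label{eq:super}
0\le\partial_tW\le K,\qquad 0\le\Delta W\le\gamma(\partial_tW)\ \text{ a.e.},\qquad (P+Kt)_+\le W\le P.
\end{equation}
If $\beta$ is concave on $I$, Proposition \ref{prop:struct}(1) shows that no flip was needed, so $\gamma$ is concave on $[0,K]$. In this case we replace $W$ and $P$ by their averages over rotations. By Jensen's inequality, \eqref{eq:super} still holds.

We claim that $\Delta\phi\le\gamma(\partial_t\phi)$ at every point where a smooth $\phi$ touches $W$ from below. Otherwise $\gamma(\partial_t\phi+c)+c\le\Delta\phi$ near that point, for some $c>0$. Then $Z=W-\phi$ satisfies $\max\{\partial_tZ,-\Delta Z\}\ge c$ a.e.\ nearby, which contradicts Lemma \ref{lem:max}.

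The rescalings $W_\lambda(x,t)=\lambda^{-2}W(\lambda x,\lambda^2t)$ also satisfy \eqref{eq:super}. In particular they are locally equi-Lipschitz. Their infimum over $\lambda>0$ is therefore continuous, and it has the same touching property \cite[Lemma 4.2]{CIL}. This infimum is invariant under rescaling, so it equals $|t|\,\overline w(x/\sqrt{|t|})$ for some $\overline w$. Testing with functions of the same form, we see that $\overline w$ is a viscosity supersolution of \eqref{eq:w}. It satisfies \eqref{eq:bounds}. Lemmas \ref{lem:exist} and \ref{lem:prof} give a profile with values in $[0,K]$, radial in the concave case. It remains to undo the normalization.
\end{proof}

\section{Porous medium type diffusion with a jump}\label{sec:jump}

\subsection{The singular points}

\begin{proof}[Proof of Theorem \ref{thm:jump}(1)]
Near a boundary point we pass to normal coordinates and reflect $u$ evenly. The mixed coefficients of the metric vanish, so we obtain a solution of \eqref{eq:main} with continuous $\sigma$, $A$ and bounded $F$. Thus the results above apply in $\overline\Omega\times(0,T)$.

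Let $X\in\Sigma$, and let $v\ge0$ be given by Corollary \ref{cor:point}. The function $\beta$ is locally Lipschitz on $(0,\infty)$, and $\beta'>0$ wherever $\beta\notin\{0,1\}$. By Proposition \ref{prop:struct}(1), the range of $v$ is $[0,K]$ with $\beta(K)=1$. Hence $\rho_*(X)=0$ and $\rho^*(X)=1$, and $\Sigma=\Sigma_1$ is closed. If $\rho S''$ has a positive lower bound near zero, then $\beta$ is Lipschitz at $0$ as well, and Proposition \ref{prop:struct}(1) cannot hold.
\end{proof}

\subsection{The critical jump}
From now on $d\ge3$, $m>1$ and
\[
\gamma(k)=\min\{k_+^{1/m},1\},\qquad a=\frac1{m-1},\qquad P=s=\frac{|y|^2}{2d},\qquad \cD=s\frac{\rm d}{{\rm d}s}.
\]
Note that $\beta=\gamma$ on $[0,1+J]$. On radial functions, $\cU=\cD-1$ and $\Delta=\frac2{d\,s}\big(\cD^2+(\frac d2-1)\cD\big)$. If $\Delta w=1$ on $[s_1,\infty)$, then $w=s-K+cs^{1-d/2}$ there, with
\begin{equation}\label{eq:K}
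K=\Big(1+\frac2{d-2}\cD\Big)(s-w)\quad\text{at every }s\ge s_1.
\end{equation}
Let $s_0=m(1+2a/d)$. Define $w^\sharp=a^{-1}(s/s_0)^{1+a}$ for $s\le s_0$, and continue it in $C^1$ by $\Delta w^\sharp=1$. Then $\cU w^\sharp$ is the function $U^\sharp$ of \eqref{eq:example}. Moreover, $w^\sharp$ solves \eqref{eq:w}--\eqref{eq:bounds}, and \eqref{eq:K} gives $K=1+J^\sharp$.

Let $K^*$ be the infimum of all $K$ for which \eqref{eq:w}--\eqref{eq:bounds} has a radial solution, and set
\[
J^*:=K^*-1\le J^\sharp.
\]
By compactness in $C^1_\loc$, the infimum is attained by some $w^*$. By minimality and Lemma \ref{lem:prof}, the profile $U^*=\cU w^*$ increases from $0$ to $K^*\ge1$. The associated entire solution has an extremal point at the origin. Since $\gamma'(1-)=1/m$, Proposition \ref{prop:struct}(1) excludes $K^*=1$. Thus $J^*>0$.

\begin{proof}[Proof of Theorem \ref{thm:jump}(3)]
For $s<s_0$ we have $\gamma'(U^\sharp)=(1+2a/d)/s$. The linearization of \eqref{eq:w} at $w^\sharp$ is therefore
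\[
\Delta z-\gamma'(U^\sharp)\,\cU z=\frac2{d\,s}\,q(\cD)z,\qquad q(\lambda)=\lambda^2-(1+a)\lambda+\frac d2+a.
\]
The discriminant of $q$ is $(a-1)^2-2d$. It is nonnegative exactly when $m\le1+1/(1+\sqrt{2d})$.

\textbf{Step 1.} Suppose that the roots $\lambda_\pm$ are real. They lie in $(0,1+a)$. Since $\cD w^*\ge0$,
\[
\cD U^*=\tfrac d2\big(s\Delta w^*-\cD w^*\big)\le\tfrac d2\,s\,(U^*)^{1/m}.
\]
As $U^*(0)=0$, this gives $U^*\le Cs^{1+a}$ and $\Delta w^*\le Cs^a$. Hence $z=w^*-w^\sharp$ and $\cD z$ are $O(s^{1+a})$ as $s\to0$. The concavity of $\gamma$ on $[0,\infty)$ gives $(\cD-\lambda_+)(\cD-\lambda_-)z\le0$ on $(0,s_0)$. Integrating twice from $s=0$, we find $(\cD-\lambda_-)z\le0$ and $z\le0$. In particular, $z\le0$ and $\cD z\le0$ at $s_0$. For $s>s_0$ we have $\Delta z\le0$, so both inequalities persist. Therefore
\[
K^*=\lim_{s\to\infty}(s-w^*)\ge\lim_{s\to\infty}(s-w^\sharp)=1+J^\sharp.
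\]

\textbf{Step 2.} Suppose that the roots are $\frac{1+a}2\pm i\omega$ with $\omega>0$. For $0<s_1<s_0$, the function
\[
z=-\omega^{-1}(s/s_1)^{(1+a)/2}\sin\big(\omega\log(s/s_1)\big)
\]
solves $q(\cD)z=0$ with $z(s_1)=0$ and $\cD z(s_1)=-1$. We can choose $s_1$ so that $\mu:=(z+\frac2{d-2}\cD z)(s_0)>0$. Continue $z$ harmonically beyond $s_0$.

Let $\overline w=w^\sharp$ on $[0,s_1]$. On $[s_1,\infty)$, let $\overline w$ solve \eqref{eq:w} with $\overline w(s_1)=w^\sharp(s_1)$ and $\cD\overline w(s_1)=\cD w^\sharp(s_1)-\e$. The function $\gamma$ is locally Lipschitz on $(0,\infty)$ and $C^1$ there except at $1$, a value which $U^\sharp$ takes only at $s_0$. Hence $(\overline w-w^\sharp)/\e\to z$ in $C^1([s_1,2s_0])$ as $\e\downarrow0$. For small $\e$, it follows that $\overline w\ge0$, and that $\cU\overline w>1$ and $\Delta\overline w=1$ on $[2s_0,\infty)$. By \eqref{eq:K},
\[
K_\e:=\lim_{s\to\infty}(s-\overline w)=1+J^\sharp-\e\mu+o(\e)\in(1,1+J^\sharp).
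\]
The kink at $s_1$ is concave. So $\overline w$ is a viscosity supersolution, and $s-\overline w$ is subharmonic and increases from $0$ to $K_\e$. Lemma \ref{lem:exist} gives $K^*\le K_\e$, that is, $J^*<J^\sharp$.
\end{proof}

\subsection{Formation of a discontinuity}

\begin{proof}[Proof of Theorem \ref{thm:jump}(2)]
Suppose that $\Sigma\ne\emptyset$. The proof of part (1) gives an entire solution with an extremal point and range $[0,K]$, where $1\le K\le1+J$. Since $\beta=\gamma$ is concave on this range, the proof of Theorem \ref{thm:crit} gives a radial solution of \eqref{eq:w}--\eqref{eq:bounds}. Hence $J\ge J^*$.

Now let $J\ge J^*$. Take $\Omega=B_L$ with volume less than $1$. Since $K^*>1$, we can choose $\tau_0\in(0,T)$ so small that $\gamma(U^*(x/\sqrt{\tau_0}))=1$ for $|x|\ge L/2$. Let $\rho_0$ be a continuous, radially nondecreasing probability density which agrees with this function in $B_{L/2}$. The solution $u$ with $\Phi=0$ is unique \cite[Theorem 6.1]{KM}. It is radially nondecreasing, being the limit of solutions of smooth uniformly parabolic approximations, whose radial derivatives obey the maximum principle.

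\textbf{Step 1. Removal of the phase $\{\rho>1\}$.} Let $\theta$ equal $1$ on $(-\infty,1+J/3]$ and $0$ on $[1+2J/3,\infty)$, and be affine in between. Let $\tilde\rho=\min\{\rho,1\}$, extended by $1$ outside $\Omega$. By Lemma \ref{lem:chain},
\begin{equation}\label{eq:ren}
\partial_t\tilde\rho=\nabla\cdot(\theta(u)\nabla u)-\theta'(u)|\nabla u|^2.
\end{equation}
Hence $\int(1-\tilde\rho(t))$ is continuous and nonincreasing. Let $t_*\in(0,T]$ be the supremum of the times at which it is positive.

For a.e.\ $t<t_*$, the function $u(\cdot,t)$ is continuous away from the origin. It takes values below $1$, and also values above $1+J$, because the mean of $\rho$ exceeds $1$. So $\{1<u<1+J\}$ is an annulus. Lemma \ref{lem:chain}, used with functions $\theta$ supported in $(1,1+J)$, shows that $u$ is harmonic in it. There we can write
\[
u=\kappa(t)-g(t)|x|^{2-d},\qquad g(t)>0,\qquad \kappa(t)\ge1+J\ge K^*.
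\]
The Dirichlet integral of $u$ over the annulus equals $c(d)Jg(t)$, so $g$ is integrable. The inner radius is bounded below on compact subsets of $[0,t_*)$, so $\kappa\in L^1_\loc([0,t_*))$.

Define $\tilde u$ on $\R^d$ to be $u$ inside the annulus, and $\kappa-g|x|^{2-d}$ on and outside it. Then $0\le\tilde u\le\kappa$ and $\tilde\rho=\gamma(\tilde u)$. The right-hand side of \eqref{eq:ren} equals $\Delta u$ where $u<1+J/3$, and vanishes where $u>1$. Therefore $\partial_t\tilde\rho=\Delta\tilde u$ in $\R^d\times(0,t_*)$.

\textbf{Step 2. Comparison in a new time variable.} Set
\[
\widetilde W=\tau_0\,w^*(x/\sqrt{\tau_0})+\int_0^t\tilde u,\qquad \tau(t)=-\tau_0+\frac1{K^*}\int_0^t\kappa.
\]
Then $\Delta\widetilde W=\tilde\rho$ and $\tau'\ge1$. In the variable $\tau$ we have $0\le\partial_\tau\widetilde W\le\min\{\tilde u,K^*\}$, and hence $\Delta\widetilde W\ge\gamma(\partial_\tau\widetilde W)$.

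Let $W^*=|\tau|\,w^*(x/\sqrt{|\tau|})$ for $\tau<0$, and $W^*=P+K^*\tau$ for $\tau\ge0$. Then $\Delta W^*=\gamma(\partial_\tau W^*)$. The two functions agree at $\tau=-\tau_0$. Both equal $P+K^*\tau+O(|x|^{2-d})$ at infinity, locally uniformly in time. At almost every point, either $\partial_\tau(W^*-\widetilde W)\ge0$ or $\Delta(W^*-\widetilde W)\le0$. Since $\Delta(1+|x|^2)^{-1/2}<0$, Lemma \ref{lem:max} applies locally to
\[
W^*-\widetilde W+\e(\tau+\tau_0)+\e(1+|x|^2)^{-1/2}
\]
and excludes a negative minimum. Letting $\e\downarrow0$, we obtain $\widetilde W\le W^*$.

\textbf{Step 3. Conclusion.} Suppose that $\tau(t)=0$ for some $t<t_*$. Then $\widetilde W(\cdot,t)-P$ is nonpositive and superharmonic, and tends to zero at infinity. So it vanishes, and $\tilde\rho(t)\equiv1$, a contradiction. Hence $\tau<0$ on $(0,t_*)$, which gives $t_*\le\tau_0<T$.

It also gives $\widetilde W(0,t)=0$ for $t<t_*$. Since $\widetilde W$ is continuous, the average of $\tilde u$ over $B_\e\times(t_1,t_2)$ tends to zero with $\e$, for all $t_1<t_2<t_*$. Thus $\rho_*(0,t_*)=0$. On the other hand, $\rho\ge1$ for $t>t_*$. So $(0,t_*)\in\Sigma$.
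\end{proof}

\section{Discussions}\label{sec:disc}

\subsection{A singular point without a jump -- an example}
The singular set can be nonempty even when $\varphi$ is continuous. In $\R^3$, direct differentiation shows that
\[
\rho=\Big(\frac{|t|}{|t|+|x|^2}\Big)^{5/2}\quad\text{solves}\quad \partial_t\rho=\Delta\Big(\frac12\rho^{1/5}-\frac16\rho^{3/5}\Big)\quad\text{for }t<0.
\]
The nonlinearity is strictly increasing on $[0,1]$ and smooth on $(0,1]$. The corresponding $U$ is a profile with $U_\infty=0$. Extended by zero, $\rho$ has one singular point. This is the flipped case of Proposition \ref{prop:struct}: a peak of constant height shrinks to a point at the extinction time.

\subsection{What remains open}
The differentiability condition in Assumption \ref{as:beta} is used only in Lemma \ref{lem:DG}, and we do not know whether it can be dropped. Our arguments rest on compactness and give no modulus of continuity. They do not show that blow-ups are unique or self-similar, and they do not decide whether $\Sigma$ is countable when $d=3$.

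\appendix

\section{Some standard tools}

The first lemma is the chain rule of \cite[Lemma 1.5]{AL}; see also \cite{Ott}.

\begin{lemma}\label{lem:chain}
Let $u$ solve \eqref{eq:main}, let $\theta$ be Lipschitz and piecewise $C^1$, and let $G(u)=\int_0^u\theta\dd\beta$. With $\mathbf q=A\nabla u+F$,
\[
\sigma\,\partial_tG(u)=\nabla\cdot(\theta(u)\mathbf q)-\theta'(u)\nabla u\cdot\mathbf q
\]
in the sense of distributions. Under the no-flux condition, this holds up to the boundary.
\end{lemma}

\begin{proof}
By linearity we may assume that $\theta$ is nondecreasing. Then $G(u(t+h))-G(u(t))$ lies between the products of $\rho(t+h)-\rho(t)$ with $\theta(u(t))$ and with $\theta(u(t+h))$. Multiply by $\sigma/h$ and by a nonnegative test function, use the equation, and let $h\to0$.
\end{proof}

\begin{lemma}\label{lem:comparison}
Let $\cO$ be a bounded Lipschitz domain.
\begin{itemize}
\item[(1)] Let $v_1$ be a bounded subsolution and $v_2$ a bounded supersolution of \eqref{eq:model} in $\cO\times(t_0,t_1)$, with $v_i\in L^2H^1$ and $\partial_t\beta(v_i)\in L^2H^{-1}$. Suppose that $(v_1-v_2)_+\in L^2H^1_0$ and $\fint_{t_0}^{t_0+h}\int_\cO(\beta(v_1)-\beta(v_2))_+\to0$ as $h\downarrow0$. Then $v_1\le v_2$ a.e.
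\item[(2)] If $\beta(0)=0$ and $0\le f\le\beta(k)$ with $k>0$, then \eqref{eq:model} has a solution $v\in L^2H^1_0$ with $0\le v\le k$, whose density attains the initial datum $f$ in $L^1$, in the sense of time averages.
\end{itemize}
\end{lemma}

\begin{proof}
For (2), see \cite{AL,Ott}. For (1), we use the inequality $\partial_t(\beta(v_1)-\beta(v_2))_+\le\Delta(v_1-v_2)_+$, proved in \cite{Ott}. Testing it with the solution $\phi\in H^1_0(\cO)$ of $-\Delta\phi=1$ gives
\[
\frac{\rm d}{{\rm d}t}\int(\beta(v_1)-\beta(v_2))_+\,\phi+\int(v_1-v_2)_+\le0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:max}
Let $Z$ be continuous on $\overline B_r(x_0)\times[t_0-r^2,t_0]$, with $\partial_tZ$ and $\Delta Z$ bounded. If $\max\{\partial_tZ,-\Delta Z\}\ge c>0$ a.e., then $Z$ does not attain its minimum at $(x_0,t_0)$.
\end{lemma}

\begin{proof}
Let $e=N$ where $\partial_tZ\ge c$, and $e=1/N$ elsewhere. For large $N$ we have $e\,\partial_tZ-\Delta Z\ge c/2$. So $Z+\delta(|x-x_0|^2+t_0-t)$ is a supersolution of a uniformly parabolic equation if $\delta>0$ is small. By the Calder\'on--Zygmund estimate it belongs to $W^{2,1}_{d+1}$ on a smaller cylinder. By the Krylov--Tso maximum principle \cite{Tso}, its minimum over that cylinder is attained on the parabolic boundary. Thus it has no strict minimum at $(x_0,t_0)$.
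\end{proof}

Finally, $\cH^\alpha_\infty(E)$ is the infimum of $\sum_j(\operatorname{diam}E_j)^\alpha$ over countable covers of $E$, with parabolic diameters. The covers may be taken open. This content has the same null sets as $\cH^\alpha$, and by \cite[2.10.19(2)]{Fed},
\begin{equation}\label{eq:density}
\limsup_{r\to0}r^{-\alpha}\,\cH^\alpha_\infty\big(E\cap\overline Q_r(X)\big)\ge1\qquad\text{for $\cH^\alpha$-a.e. }X\in E.
\end{equation}
For $\alpha=0$ the content of every nonempty set is $1$, and \eqref{eq:density} holds at every point of $E$.

\begin{thebibliography}{CHKL26}

\bibitem[AL83]{AL} H. W. Alt and S. Luckhaus. Quasilinear elliptic-parabolic differential equations. \emph{Math. Z.} 183 (1983), 311--341.

\bibitem[AC83]{AC} D. G. Aronson and L. A. Caffarelli. The initial trace of a solution of the porous medium equation. \emph{Trans. Amer. Math. Soc.} 280 (1983), 351--366.

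\bibitem[Caf98]{Caf} L. A. Caffarelli. The obstacle problem revisited. \emph{J. Fourier Anal. Appl.} 4 (1998), 383--402.

\bibitem[CE83]{CE} L. A. Caffarelli and L. C. Evans. Continuity of the temperature in the two-phase Stefan problem. \emph{Arch. Rational Mech. Anal.} 81 (1983), 199--220.

\bibitem[CHKL26]{CHKL} F. M. Cassanello, E. Henriques, L. Kurki Sch\"atzler and N. Liao. Critical regularity for doubly nonlinear equations. arXiv:2612.12355.

\bibitem[CIL92]{CIL} M. G. Crandall, H. Ishii and P.-L. Lions. User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.} 27 (1992), 1--67.

\bibitem[DH06]{DH} C. De Coster and P. Habets. \emph{Two-point boundary value problems: lower and upper solutions}. Elsevier, 2006.

\bibitem[DiB83]{DiB} E. DiBenedetto. Continuity of weak solutions to a general porous medium equation. \emph{Indiana Univ. Math. J.} 32 (1983), 83--118.

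\bibitem[DG87]{DG} E. DiBenedetto and R. Gariepy. Local behavior of solutions of an elliptic-parabolic equation. \emph{Arch. Rational Mech. Anal.} 97 (1987), 1--17.

\bibitem[DV95]{DV} E. DiBenedetto and V. Vespri. On the singular equation $\beta(u)_t=\Delta u$. \emph{Arch. Rational Mech. Anal.} 132 (1995), 247--309.

\bibitem[EE91]{EE} V. M. Entov and P. I. Etingof. Bubble contraction in Hele-Shaw cells. \emph{Quart. J. Mech. Appl. Math.} 44 (1991), 507--535.

\bibitem[Fed69]{Fed} H. Federer. \emph{Geometric measure theory}. Springer, 1969.

\bibitem[Fed70]{Fed70} H. Federer. The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension. \emph{Bull. Amer. Math. Soc.} 76 (1970), 767--771.

\bibitem[GL21]{GL} U. Gianazza and N. Liao. Continuity of the temperature in a multi-phase transition problem. arXiv:2109.04435.

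\bibitem[JL73]{JL} D. D. Joseph and T. S. Lundgren. Quasilinear Dirichlet problems driven by positive sources. \emph{Arch. Rational Mech. Anal.} 49 (1973), 241--269.

\bibitem[KS25]{KS} D. Kriventsov and M. Soria-Carro. An elliptic-parabolic free boundary problem with discontinuous data. arXiv:2508.13299.

\bibitem[KM19]{KM} D. Kwon and A. R. M\'esz\'aros. Degenerate nonlinear parabolic equations with discontinuous diffusion coefficients. arXiv:1907.11319.

\bibitem[LW99]{LW} F. Lin and C. Wang. Harmonic and quasi-harmonic spheres. \emph{Comm. Anal. Geom.} 7 (1999), 397--429.

\bibitem[Ott96]{Ott} F. Otto. $L^1$-contraction and uniqueness for quasilinear elliptic-parabolic equations. \emph{J. Differential Equations} 131 (1996), 20--38.

\bibitem[Sac83]{Sac} P. E. Sacks. Continuity of solutions of a singular parabolic equation. \emph{Nonlinear Anal.} 7 (1983), 387--409.

\bibitem[Tso85]{Tso} K. Tso. On an Aleksandrov--Bakel'man type maximum principle for second-order parabolic equations. \emph{Comm. Partial Differential Equations} 10 (1985), 543--553.

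\bibitem[Zie82]{Zie} W. P. Ziemer. Interior and boundary continuity of weak solutions of degenerate parabolic equations. \emph{Trans. Amer. Math. Soc.} 271 (1982), 733--748.

\end{thebibliography}

\end{document}
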